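# Type I blow-up for the energy-critical fractional heat equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study nonnegative solutions of $u_t+(-\Delta)^su=u^p$ in $\mathbb R^n$, $0<s<1$, at the Sobolev exponent, where Liouville theorems fail and no Giga–Kohn monotonicity formula is known. We first prove a Harnack inequality for solutions that dissipate little energy. We then derive an almost monotonicity formula whose error is controlled by this inequality. Together they show that for $2s<n<6s$ every finite time blow-up is of type I, with no assumption of symmetry, monotonicity, decay or finite energy. For finite energy data we also prove that blow-up forces the energy to $-\infty$ in every dimension $n>2s$, and that global solutions are bounded when $n>4s$.

## 1. Introduction

This paper concerns the blow-up rate of nonnegative solutions of
$$\frac{\partial u}{\partial t}+(-\Delta)^su=u^p,\quad x\in\mathbb R^n,\qquad p=\frac{n+2s}{n-2s}.\tag{1.1}$$
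Throughout, $0<s<1$, $n>2s$, and
$$(-\Delta)^su(x)=C_{n,s}\,P.V.\int_{\mathbb R^n}\frac{u(x)-u(y)}{|x-y|^{n+2s}}\,dy .$$
A *solution on* $[t_1,t_2)$ is a nonnegative mild solution which is bounded on $\mathbb R^n\times[t_1,t']$ for each $t'<t_2$. It is classical for $t>t_1$. Blow-up at time $T$ is of *type I* if $\|u(t)\|_\infty\le C(T-t)^{-1/(p-1)}$, and of *type II* otherwise.

Blow-up rates and a priori bounds are the main purpose of parabolic Liouville theorems [18]. They are the stated motivation of Chen and Wu [4], who proved a half-space Liouville theorem for the fractional equation with $1<p\le\frac{n-1+2s}{n-1}$. At the exponent in (1.1) this route is closed, because there are stationary solutions, the *bubbles*
$$W_{\lambda,\xi}(x)=c_{n,s}\Big(\frac{\lambda}{\lambda^2+|x-\xi|^2}\Big)^{\frac{n-2s}2}.$$
The question is whether a bubble can shrink to a point in finite time.

For the Laplacian, subcritical blow-up is of type I by Giga and Kohn [12], and the optimal Liouville theorem is due to Quittner [19]. At the critical exponent, type II blow-up of positive radial solutions was excluded in [11, 16]. Wang and Wei [22] removed the symmetry for $n\ge7$ and posed the case $3\le n\le6$ as an open question. Their proof starts from the Giga–Kohn monotonicity formula.

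For the fractional Laplacian, type I estimates were obtained in [10] below the Fujita exponent or for solutions increasing in time, and in [8] for $s=\frac12$, $n\le4$ and part of the subcritical range. Recent results for the different operator $(\partial_t-\Delta)^s$ are in [13, 20]. For (1.1), infinite time blow-up in bounded domains was constructed in [17]. Chen, Wei and Zhou [2] constructed finite time type II blow-up for the nonlinearity $|u|^{p-1}u$ when $4s<n<6s$. We know of no earlier upper bound on the blow-up rate of general nonnegative solutions of (1.1), in any dimension.

Set
$$m=\frac{n-2s}2,\qquad \gamma=\frac ms=\frac2{p-1},\qquad w(x)=(1+|x|^2)^{-\frac{n+2s}2}.$$
For $t<0$ put
$$r(t)=|t|^{\frac1{2s}},\qquad q(t)^2=\int_{\mathbb R^n}u_t^2(x,t)\,w\Big(\frac x{r(t)}\Big)dx .$$
Our key ingredient is the following.

**Theorem 1.1** (Harnack inequality). *Let $2s<n<6s$. There are $\delta,\beta,C>0$, depending only on $n$ and $s$, with the following property. Let $u$ be a solution on $[-1,0)$, let $-\frac12\le t^*<0$, and assume $\int_{-1}^{t^*}q^2\,dt\le\delta$. Then*
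$$u(x,t^*)\le C\max\{r(t^*)^{-m},\,a^{-\beta}\}\quad\text{for }|x|\le r(t^*),\qquad\text{where } a=\int_{\mathbb R^n}u(y,-1)w(y)\,dy .$$

Since $u\ge ca$ in $B_1\times[-\frac12,0)$, this is a parabolic form of Schoen's sup–inf inequality. It leads to our main result.

**Theorem 1.2** (Type I blow-up). *Let $2s<n<6s$, and let $u$ be a solution on $[0,T)$, $T<\infty$, with initial value $u_0$. Then*
$$\|u(t)\|_\infty\le C(T-t)^{-\frac1{p-1}},\qquad 0\le t<T,$$
*where $C$ depends only on $n$, $s$ and an upper bound for $T\|u_0\|_\infty^{p-1}$. Moreover, the maximal existence time is a continuous function of the nonnegative datum $u_0\in L^\infty(\mathbb R^n)$.*

The rate is optimal, by comparison with the ordinary differential equation. By [2], the sign condition cannot be dropped. The range $2s<n<6s$ corresponds to the dimensions $3,4,5$ for the Laplacian, which are outside the scope of [22].

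The main difficulty is that nothing bounds the number of bubbles near a singular point. The energy on a shrinking ball is monotone only up to an error $Ca^{2/p}$ at each scale, where $a$ is the scale invariant mean of $u$, and these errors need not be summable. However, the same quantity $a$ is a positive background, which forces small bubbles to spread out. By Theorem 1.1, as long as a small bubble is present, either $a$ is tiny or enough energy is dissipated to pay for the error.

The use of the sign of the background goes back to Schoen's work on the Yamabe problem; see [14] for the fractional elliptic case and [22] for the heat equation. We combine it with a modulated decomposition, as in [5], and with a test function that follows one bubble and sees all the others with a favourable sign. For $n\le4s$ the law for the scale of a bubble is nonlocal in time, as is known for the Laplacian [7, 11], and a separate argument is needed.

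The method also gives information in every dimension. Let
$$E(u)=\frac12\|(-\Delta)^{s/2}u\|_2^2-\frac1{p+1}\|u\|_{p+1}^{p+1}.$$

**Theorem 1.3** (Energy collapse). *Let $n>2s$ and $0\le u_0\in H^s\cap L^\infty$. Let $T$ be the maximal existence time.*

*(i) If $T<\infty$, there are $c,C>0$ such that $E(u(t))\le C-c\,|\log(T-t)|$. In particular $\|u(t)\|_{p+1}\to\infty$ as $t\to T$.*

*(ii) If $n>4s$, then*
$$\|u(t)\|_\infty\le C\|u_0\|_\infty\, e^{C(E(u_0)-E(u(t)))},\qquad C=C(n,s).$$
*If in addition $T=\infty$, then $u$ is bounded.*

**Remark 1.4.** We do not prove the type I rate for $n\ge6s$, where the background acts too slowly on small bubbles for our argument. In those dimensions Theorem 1.3 excludes blow-up with bounded energy. The proofs use $s<1$ in several places.

Section 2 describes the dynamics of one bubble. Theorems 1.1, 1.2 and 1.3 are proved in Sections 3, 4 and 5. The Appendix contains the kernel estimates.

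## 2. Dynamics of one bubble

We write $\lesssim$ and $\approx$ for inequalities with constants depending only on $n,s$. The scaling $u\mapsto\lambda^mu(\lambda x,\lambda^{2s}t)$ preserves (1.1) and $\int q^2dt$.

Let $P_h$ denote both $e^{-h(-\Delta)^s}$ and its kernel. It is standard (see [1]) that
$$P_h(x)\approx h\,(h^{\frac1{2s}}+|x|)^{-n-2s},\qquad|\nabla^jP_h(x)|\lesssim(h^{\frac1{2s}}+|x|)^{-j}P_h(x).\tag{2.1}$$
Put
$$G_\sigma=\int_0^\sigma P_h\,dh,\qquad G=G_\infty,\qquad g(\sigma)=\int_\sigma^\infty P_h(0)\,dh=g_0\sigma^{-\gamma}.$$

Duhamel's formula gives, for $\tau\le t$,
$$P_hu(t)=P_{h+t-\tau}u(\tau)+\int_\tau^tP_{h+t-t'}u^p(t')\,dt'.\tag{2.2}$$
If $u$ exists on $[t,t+h)$, then $y(t')=P_{t+h-t'}u(x,t')$ satisfies $y'\ge y^p$ by Jensen's inequality. Hence, as in [21],
$$P_hu(t)\lesssim h^{-\gamma/2}.\tag{2.3}$$
We also note that
$$w\big((x-\xi)/\rho\big)\lesssim w(x/r)\qquad\text{if }\rho\le r,\ |\xi|\le4r.\tag{2.4}$$

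Finally, we use the interior Hölder estimate: bounds for $u$ in $B_1\times[-1,0]$ and for $\sup_t\int uw$ give a Hölder bound in $B_{1/2}\times[-\frac12,0]$. This follows from [9] after a cut-off.

**Lemma 2.1.** *Let $u_j$ be solutions on $[-2,T_j)$ with $T_j\to\infty$ and $u_j(0,0)\ge c>0$. Assume that for every $R$,*
$$\limsup_{j\to\infty}\sup_{B_R\times[-2,0]}u_j<\infty,\qquad\int_{-2}^0\int_{B_R}(\partial_tu_j)^2\to0 .$$
*Then a subsequence converges to a bubble, locally uniformly in $\mathbb R^n\times[-1,0]$.*

**Proof.** By (2.3), $\int_{|x|>R}u_jw\lesssim R^{-2s-m}$ for large $j$. The Hölder estimate therefore gives a nonzero, time independent limit $U$ with $(-\Delta)^sU=U^p$ and $P_hU\lesssim h^{-\gamma/2}$. Hence $U=G*U^p$, and $U$ is a bubble by the classification of Chen, Li and Ou [3]. ∎

Let $u$ be a solution existing up to time $0$. We say that $u$ *carries an $\varepsilon$-bubble* $(\lambda,\xi)$ at time $t$ if $\lambda\le\varepsilon r(t)$, $|\xi|\le4r(t)$, and $W=W_{\lambda,\xi}$, $v=u(t)-W$ satisfy
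$$|v|\le\varepsilon\lambda^{-m}\ \text{ in }B_{\lambda/\varepsilon}(\xi),\qquad\int v\,\partial_\lambda(W^p)=0,\qquad\int v\,\nabla(W^p)=0.\tag{2.5}$$

Let $X=L^1(w\,dx)$. After normalizing to $(\lambda,\xi)=(1,0)$, (2.3) shows that $\|v\|_X\to0$ as $\varepsilon\to0$. The derivatives of $W^p$ in the parameters are $O(w)$. So, by the implicit function theorem, a function close to a bubble in $X$ has unique nearby parameters satisfying the orthogonality conditions.

When we speak of an $\varepsilon$-bubble on a time interval, its parameters are understood to be continuous, and hence $C^1$. Differentiating (2.5) gives
$$|\lambda'|+|\xi'|\lesssim\lambda^{1-s}q.\tag{2.6}$$
Suppose $\tau<t$ and $\int_\tau^tq^2\le1$. With $Q=\int_\tau^tq$ and $L^{2s}=\lambda(\tau)^{2s}+t-\tau$, it follows that
$$|\lambda(t)^s-\lambda(\tau)^s|\lesssim Q,\qquad\lambda(t)+(t-\tau)^{\frac1{2s}}\approx L,\qquad|\xi(t)-\xi(\tau)|\lesssim L^{1-s}Q\lesssim L.\tag{2.7}$$

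**Lemma 2.2.** *For each small $\varepsilon$ there are $\Lambda,\delta>0$ such that the following holds whenever $\ell\le\delta r(t)$, $|x|\le3r(t)$ and $\int_{t-\Lambda\ell^{2s}}^tq^2\le\delta$.*

*(i) If $u(x,t)=\ell^{-m}$, then at some time in $[t-\Lambda\ell^{2s},t]$ the solution carries an $\varepsilon$-bubble with $\lambda\lesssim\ell$ and $|\xi-x|\le\Lambda\ell$.*

*(ii) If $u$ carries the $\varepsilon$-bubble $(\ell,x)$ at time $t$, then either this bubble continues to $[t-\ell^{2s},t]$, or there is a bubble as in (i) with $\lambda\le\ell/2$.*

**Proof.** Fix $K\ge2$. By Lemma 2.1, there is $\Lambda_1$ such that, for small $\delta$, the conditions $u(x,t)\gtrsim\ell^{-m}$ and
$$u\le K\ell^{-m}\quad\text{in }B_{\Lambda_1\ell}(x)\times[t-2\ell^{2s},t]$$
imply that $u$ carries an $\varepsilon$-bubble on $[t-\ell^{2s},t]$ with $\lambda+|\xi-x|\lesssim\ell$.

For (i) we use the doubling argument of [18]. Take $K=2$, and whenever the upper bound fails, move to a point where it fails. The scales decrease geometrically, and the process stops because $u$ is bounded.

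For (ii), take $K$ large. If the upper bound holds, the resulting bubble continues the given one, by local uniqueness of the parameters. If it fails at some point, apply (i) there. ∎

We now construct the test function. Parametrize $W$ by $\xi$ and by its mass $\mu=\int W^p=c\lambda^m$. Set
$$\zeta=\partial_\mu W=c\,\frac{|x-\xi|^2-\lambda^2}{(\lambda^2+|x-\xi|^2)^{m+1}},\qquad\omega=(-\Delta)^s\zeta=pW^{p-1}\zeta .$$
Then $\int\omega=1$. For $\sigma=\rho^{2s}$ define
$$\psi=G_\sigma*\omega=\zeta-P_\sigma\zeta,\qquad\psi^*=(\lambda+|x-\xi|)^{-2m}\Big(1+\frac{|x-\xi|}\rho\Big)^{-4s}.$$

Let $F(\mu)$ be a primitive of $\int W\partial_\mu\zeta$. If $m\ne2s$, we take $F$ to be a constant multiple of $\lambda^{2s-m}$. With $N=u^p-W^p-pW^{p-1}v\ge0$, put
$$\Theta=\int u\psi-F(\mu),\qquad I=\int u\psi^*,\qquad\mathcal N=\int N\psi^*,$$
$$\mathcal B=\mathcal N+P_\sigma u(\xi)+\mu g(\sigma),\qquad\mathcal T=\xi'\cdot\int u\nabla\psi .$$
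Note that $I\gtrsim\lambda^{2s-m}$, and that $I\gtrsim hP_hu(\xi)$ for $\lambda^{2s}\le h\le\sigma$.

**Proposition 2.3.** *Let $u$ carry an $\varepsilon$-bubble on $[t_1,t_2]$. Let $\sigma'(t)=-\frac12$ and $\lambda/\varepsilon\le\rho\le r$ on this interval. There is $c_0=c_0(n,s)>0$ such that for every $\kappa>0$ and all $\varepsilon\le\varepsilon_\kappa$,*
$$\Theta'\ge c_0\mathcal N+\tfrac12P_\sigma u(\xi)-\mu g(\sigma)-\kappa\mathcal B-C_\kappa q^2I-|\mathcal T|.\tag{2.8}$$
*If moreover $\int_{t_1}^{t_2}q^2\le\delta\le1$, then*
$$\int_{t_1}^{t_2}|\mathcal T|\lesssim\sqrt\delta\Big(J+\int_{t_1}^{t_2}\mathcal N\Big),\qquad J=\sup_{[t_1,t_2]}\Big(I(t)+\int_{t_1}^t\frac{\mu(\tau)\,d\tau}{(\lambda(\tau)^{2s}+t-\tau)^\gamma}\Big).\tag{2.9}$$

**Proof.** The proof has three steps. In the first two we fix $t$ and normalize $(\lambda,\xi)=(1,0)$, and $o(1)$ refers to $\varepsilon\to0$.

*Step 1. Elliptic estimates.* Write $\langle f\rangle_R=P_{R^{2s}}|f|(0)$, so that $\langle f\rangle_1\approx\|f\|_X$. Since $v\ge-W$ and $p>1$,
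$$W^{p-1}|v|\lesssim(W^pN)^{1/2}+N,\qquad W^{p-1}|v|\le\eta N+C_\eta W^p\quad(\eta>0).\tag{2.10}$$

We first claim that
$$\mathcal R:=\int W^{p-1}|v|(\rho+|x|)^{-2m}=o(1)\mathcal B.\tag{2.11}$$
The ball $B_R$ contributes at most $C_R\,\varepsilon\rho^{-2m}$. By (2.10), the region $R\le|x|\le\rho$ contributes at most $C\eta\mathcal N+C_\eta R^{-2s}\rho^{-2m}$. The rest contributes at most $C\rho^{-2s}\langle v\rangle_\rho$. Since $\rho^{-2m}+\langle v\rangle_\rho\lesssim\mathcal B$, the claim follows by choosing $\eta$, then $R$, then $\varepsilon$.

Let $\mathcal Kv=G*(pW^{p-1}v)$. Under stereographic projection, $v\mapsto v/W$ identifies $X$ with $L^1(\mathbb S^n)$, and $\mathcal K$ with a multiple of the Riesz potential on the sphere. Thus $\mathcal K$ is compact. The kernel of $1-\mathcal K$ corresponds to the first spherical harmonics, that is, it is spanned by $\zeta$ and the $\partial_iW$ [6]. Also $\int(v-\mathcal Kv)\omega=0$, while $\int\omega=1$. By (2.5), for every constant $b$,
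$$\|v\|_X+|b|\lesssim\|v-\mathcal Kv-b\|_X.\tag{2.12}$$

From $(-\Delta)^sv=pW^{p-1}v+N-u_t$ we get
$$v-\mathcal Kv=G_\sigma*N+P_\sigma v-P_\sigma\mathcal Kv-G_\sigma*u_t .$$
Let $1\le R\le\rho$. The first three terms on the right have $\langle\cdot\rangle_R\lesssim\mathcal B$, by (2.11).

For the last term take $b=-\int u_t\,P_1G_\sigma$. By Lemma 6.1(b), $\langle G_\sigma*u_t+b\rangle_R\lesssim\int|u_t|k_R$, where
$$k_R(x)=\psi^*(x)\min\Big\{1,\frac R{\min(|x|,\rho)}\Big\}^s .$$
Direct integration gives $\int k_R^2/w(x/\rho)\,dx\lesssim R^{2\nu}$, where $\nu=s-m$ if $m<s$, and $\nu=1-s$ if $m\ge s$. By (2.4), $\int|u_t|k_R\lesssim qR^\nu$.

Apply (2.12), using these bounds with $R=1$. Since $\langle\mathcal Kv\rangle_R\lesssim\|v\|_X$, we then obtain
$$\langle v\rangle_R\lesssim\mathcal B+qR^\nu,\qquad1\le R\le\rho.\tag{2.13}$$

We need two consequences. First, let $A$ be the constant in Lemma 6.1(c). In $B_{2A}$ we have $|(-\Delta)^sv|\lesssim|v|+|u_t|$, so interior regularity gives $\|v\|_{L^2(B_A)}\lesssim\|v\|_X+q$. Since $\|v\|_X=o(1)$, (2.13) yields
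$$\int_{B_A}N\lesssim\|v\|_X^2+q^2\lesssim o(1)\mathcal B+q^2.\tag{2.14}$$

Second, by Lemma 6.1(d),
$$Y:=\int|v||\partial_\mu\psi|\lesssim\langle v\rangle_\rho+\sum_{1\le R=2^j\le\rho}R^{2s-2}\langle v\rangle_R .$$
We claim that $Y\lesssim\mathcal B+qI^{1/2}$. For $m\ge s$ this is immediate from (2.13).

For $m<s$, let $R_1=C_1I^{1/(2\nu)}$ with $C_1$ large. The terms with $R\le R_1$ are handled by (2.13). If $R_1\le R\le\rho$, then
$$\langle u\rangle_R\lesssim IR^{-2s}\le C_1^{-2\nu}R_1^{-2m},\qquad\langle W\rangle_R\approx R^{-2m}.$$
Hence $\langle v\rangle_R\lesssim R_1^{-2m}\lesssim\langle v\rangle_{R_1}$, and the claim follows.

By (2.3) we also have $Y\lesssim1$. Therefore
$$Y^2\lesssim\mathcal B+q^2I.\tag{2.15}$$

*Step 2. Proof of (2.8).* Since $(-\Delta)^s\psi=\omega-P_\sigma\omega$,
$$\int u_t\psi=\int N\psi+\int vP_\sigma\omega-\int pW^{p-1}v\,P_\sigma\zeta .$$
Using $\partial_\sigma\psi=P_\sigma\omega$ and the definition of $F$, we obtain
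$$\Theta'=\int N\psi+\int\Big(\frac u2-W\Big)P_\sigma\omega-\int pW^{p-1}v\,P_\sigma\zeta+\mu'\int\big(v\,\partial_\mu\psi-WP_\sigma\partial_\mu\zeta\big)-\mathcal T .$$

By Lemma 6.1(a),(c), the first term is at least $c_0\mathcal N-C\int_{B_A}N$, and (2.14) applies. By Lemma 6.1(c) and $P_\sigma W(0)\le\mu g(\sigma)$, the second term is at least $\frac12P_\sigma u(0)-\mu g(\sigma)-o(1)\mathcal B$. The third term is $O(\mathcal R)$.

Since $s<1$, the function $\partial_\mu\zeta$ is integrable. So the fourth term is $O\big(q(Y+\rho^{-2m})\big)$. Now (2.11), (2.15) and Young's inequality give (2.8).

*Step 3. Proof of (2.9).* For $\tau<t$ let $k=P_{t-\tau}\nabla\psi(\cdot,t)$. By Duhamel's formula,
$$\int u(t)\nabla\psi=\int u(t_1)\,k|_{\tau=t_1}+\int_{t_1}^t\int u^p(\tau)\,k\,dx\,d\tau .$$

Fix $\tau$ and normalize $(\lambda(\tau),\xi(\tau))=(1,0)$. The symbols $W,N,\mathcal N,\rho,\psi^*$ now refer to time $\tau$, and $L,Q$ are as in (2.7). Put
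$$\Omega=(L+|x|)^{-2m-2}(1+|x|/\rho)^{-4s}.$$
The function $\tilde k=k(\cdot+\xi(t))$ is odd. Since $t-\tau+\sigma(t)\le2\sigma(\tau)$, Lemma 6.1(a) and (2.7) give
$$|k|\lesssim(L+|x|)\Omega,\qquad|\tilde k|\lesssim|x|\Omega,\qquad|k-\tilde k|\lesssim L^{1-s}Q\,\Omega,\qquad|\xi'(t)|\lesssim L^{1-s}q(t).$$
By the Cauchy–Schwarz inequality in $t$,
$$\int_\tau^{t_2}L^{1-s}q(t)\,(L+|x|)\Omega\,dt\lesssim\sqrt\delta\,\psi^*(x).\tag{2.16}$$
Thus the initial term contributes at most $C\sqrt\delta\,I(t_1)$ to $\int|\mathcal T|$.

Since $\int W^p\tilde k=0$, we may write
$$\int u^pk=\int u^p(k-\tilde k)+\int(u^p-W^p)\tilde k .$$
We use $u^p\lesssim W^p+N$ in the first integral. In the second we use (2.10) and $\int W^p|x|^2\Omega^2/\psi^*\lesssim L^{-n-2}$. This gives
$$\Big|\int u^pk\Big|\lesssim\int N(L+|x|)\Omega+QL^{-2m-1-s}+\mathcal N^{1/2}L^{-\frac n2-1}.$$

Let $q^*$ be the Hardy–Littlewood maximal function of $q\mathbf 1_{[t_1,t_2]}$. Then $Q\lesssim(t-\tau)q^*(t)$ and $\int q^{*2}\lesssim\delta$. Multiply the last estimate by $L^{1-s}q(t)$ and integrate in $t$, using (2.16) and the fact that $L^{-s-n/2}=(1+t-\tau)^{-1-\gamma/2}$ is integrable. In the original variables the result is at most a constant times
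$$\sqrt\delta\,\mathcal N(\tau)+\mu(\tau)\int_\tau^{t_2}\frac{q(t)q^*(t)\,dt}{(\lambda(\tau)^{2s}+t-\tau)^\gamma}+\big(\lambda(\tau)^{2s-m}\mathcal N(\tau)\big)^{1/2}q^*(\tau).$$
Integrating in $\tau$ and using $\lambda^{2s-m}\lesssim I$ gives (2.9). Proposition 2.3 is proved. ∎

## 3. The Harnack inequality

When $n>4s$, a bubble cannot shrink without dissipating energy.

**Lemma 3.1.** *Let $n>4s$. There are $\delta,\Lambda>0$ with the following property. Let $u$ be a solution on $[t_1,0)$ with $u(x_0,t_0)=\ell^{-m}$, where*
$$|x_0|\le2r(t_0),\qquad\ell\le\delta r(t_0),\qquad h:=t_0-t_1\ge\Lambda\ell^{2s},\qquad\int_{t_1}^{t_0}q^2\le\delta .$$
*Assume that*
$$u(x,t)\le2\ell^{-m}\quad\text{for }t_1\le t\le t_0,\quad|x-x_0|\le\Lambda\ell+\ell^{1-s}(t_0-t)^{1/2}.\tag{3.1}$$
*Then $\|u(t_1)\|_\infty>\frac12\ell^{-m}$ and $hP_hu(x_0,t_1)\lesssim\ell^{2s-m}$.*

**Proof.** Scale so that $\ell=1$. Here $o(1)$ refers to $\delta\to0$ and $\Lambda\to\infty$. By Lemma 2.1, $u$ carries an $o(1)$-bubble at $t_0$, with $\lambda(t_0)\approx1$, $|\xi(t_0)-x_0|\lesssim1$ and $\max W\ge1-o(1)$.

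Follow this bubble backward as long as $\lambda\le2\lambda(t_0)$ and $t\ge t_1+C$, where $C$ is a fixed large constant. By (2.6),
$$|\xi(t)-x_0|\lesssim1+\sqrt{\delta(t_0-t)}.$$
So (3.1) gives $u\le2$ in $B_{\Lambda/2}(\xi(t))\times[t_1,t]$, and in particular $\lambda\approx1$. By Lemma 2.1 the bubble can always be continued, and it remains an $o(1)$-bubble.

Let $\sigma=\sigma_0+\frac12(t_0-t)$. We let $\sigma_0\le\min(h,|t_0|)$ tend to infinity so slowly that $\int|v|\psi^*=o(1)$ at time $t_0$.

Since $n>4s$, the function $W^2$ is integrable. Thus $H(\mu)=\int W\zeta-F(\mu)$ is well defined, and $H'=\int\zeta^2>0$. Moreover $\int v_-\psi^*=o(1)$, because $v_-\le W$. By Lemma 6.1(c),
$$\Theta(t)\ge H(\mu(t))+c\int v_+\psi^*-o(1),\qquad\Theta(t_0)=H(\mu(t_0))+o(1).$$

Since $\gamma>1$, we have $\int\mu g(\sigma)\,dt=o(1)$ and $J\le\sup I+C$. Fix $\kappa$ small, integrate (2.8) over $[t,t_0]$ and use (2.9). We obtain
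$$H(\mu(t))+c\int v_+\psi^*\le H(\mu(t_0))+o(1)(1+\sup I).$$
As $I\le\int v_+\psi^*+C$, it follows that $\sup I\lesssim1$ and $\mu(t)\le(1+o(1))\mu(t_0)$.

The bubble therefore reaches the time $t=t_1+C$ with height at least $1-o(1)$. Since $\|u(t)-u(t_1)\|_{L^2(B_1(\xi(t)))}=o(1)$, the first assertion follows. At the same time $t$ we have $\sigma\approx h$. Hence (2.2) gives
$$hP_hu(x_0,t_1)\lesssim\sigma P_\sigma u(\xi,t)\lesssim I\lesssim1,$$
which is the second assertion. ∎

For $n\le4s$ a bubble may shrink with little dissipation. We first prove a weak form of Theorem 1.1, in which $\delta$ depends on $a$.

**Lemma 3.2.** *Let $n\le4s$. For each $a>0$ there are $\delta,M>0$ such that every solution on $[-1,0)$ with $P_1u(0,-1)\ge a$ and $\int_{-1}^{-1/2}q^2\le\delta$ satisfies $u(0,-\frac12)\le M$.*

**Proof.** Let $\sigma_0\le\frac14$, to be chosen in terms of $a$. On $[-\frac34,-\frac12]$ put
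$$\sigma(t)=\sigma_0-\tfrac12\big(t+\tfrac12\big),\qquad U(x,t)=\int_0^{\sigma(t)}P_hu(x,t)\,dh .$$
Since $\gamma\le1$, (2.1) and (2.3) give $P_hu\lesssim h^{-1/2}$ and $|\nabla P_hu|\lesssim h^{-\frac12-\frac1{2s}}$. Together with (2.2), this yields $0\le U\lesssim\sigma^{1/2}$ and
$$U(x',t')\le U(x,t)+C|x-x'|^s+C(t-t')^{1/2}\qquad\text{for }t'\le t.\tag{3.2}$$

Consider an $\varepsilon$-bubble in this time interval with $\lambda\le\varepsilon\rho$. Since $\int u\psi=\int U\omega$,
$$|\Theta-U(\xi,t)|\lesssim\lambda^s.\tag{3.3}$$
Also $I\lesssim1$ and $P_\sigma u(\xi)\gtrsim a$. By (2.6) and Lemma 6.1(a),
$$|\mathcal T|\lesssim q\,\lambda^{1-s}\int_{\lambda^{2s}}^\sigma h^{-\frac1{2s}}P_hu(\xi)\,dh\lesssim q .$$
With $\kappa$ and $\varepsilon$ fixed and small, (2.8) becomes
$$\Theta'\ge ca-C\lambda^m\sigma_0^{-\gamma}-C(q+q^2).\tag{3.4}$$

Suppose the lemma fails. Then there is a sequence of solutions with $\delta\to0$ and $u(0,-\frac12)\to\infty$. Lemma 2.2(i) gives a bubble of scale $o(1)$ near $(0,-\frac12)$. Follow it backward by Lemma 2.2(ii), jumping to the smaller bubble whenever it does not continue.

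Between jumps, the total variation of $\lambda^s$ is at most $C\int q=o(1)$. Each jump lowers $\lambda^s$ by at least a fixed fraction. Hence $\lambda=o(1)$ throughout, and the scales $\lambda_i$ at which we jump satisfy $\sum\lambda_i^s=o(1)$. So $\xi=o(1)$, and the jumps skip a total time $o(1)$. Since $u$ is bounded, the process reaches $t=-\frac23$ in finitely many steps.

By (3.2) and (3.3), the $i$-th jump raises $\Theta$ by at most $C\lambda_i^s$. Integrating (3.4) along the chain gives $C\sigma_0^{1/2}\ge ca/6-o(1)$. This is false if $\sigma_0$ is small. ∎

**Proof of Theorem 1.1.** Let $u(x,t^*)=\ell_0^{-m}$ with $|x|\le r(t^*)$. We may assume that $\ell_0/r(t^*)$ is as small as we wish. We must bound $a$ by a positive power of $\ell_0$.

**Case (a): $4s<n<6s$.** Start from $(x_0,t_0)=(x,t^*)$. Given $(x_i,t_i)$, put $\ell_i=u(x_i,t_i)^{-1/m}$ and $h_i=\ell_i^{s-m/2}$. If (3.1), written for this point and the interval $[t_i-h_i,t_i]$, fails somewhere, let $(x_{i+1},t_{i+1})$ be such a point.

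Then $\ell_{i+1}\le2^{-1/m}\ell_i$. Hence $\sum h_i\le\frac14$, and
$$|x_i|\le r(t^*)+\sum_{j<i}\big(\Lambda\ell_j+\ell_j^{1-s}r(t_i)^s\big)\le2r(t_i).$$
The process stops because $u$ is bounded. At the last point, (2.2) and Lemma 3.1 give
$$a\lesssim P_{h_i}u(x_i,t_i-h_i)\lesssim\ell_i^{s-m/2}\le\ell_0^{s-m/2}.$$

**Case (b): $n\le4s$.** We proceed in three steps.

*Step 1. One bubble can be followed without jumps.* Suppose $u$ carries an $\varepsilon$-bubble with $|\xi|\le3r$, and rescale so that it is $W_{1,0}$ at time $0$. Then $\|u(\tau)-u(0)\|_{L^2(B_1)}\lesssim\sqrt\delta$ for $-3\le\tau\le0$. So $P_1u\ge c_R>0$ in $B_R\times[-3,0]$ for every $R$.

Translates of Lemma 3.2 now bound $u$ in $B_R\times[-2,0]$, once $\delta$ and $\lambda/r$ are small in terms of $R$. By Lemma 2.1, the bubble continues to $[-1,0]$ if $\delta$ and $\lambda/r$ are small in terms of $\varepsilon$.

Start from the bubble given by Lemma 2.2(i), at a time $t_0\in[-\frac58,t^*]$, with $\lambda(t_0)\lesssim\ell_0$. Put
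$$\sigma=\sigma_0+\tfrac12(t_0-t),\qquad\sigma_0=4\big(\lambda(t_0)/\varepsilon\big)^{2s}.$$
For small $\delta$, (2.6) shows that $\lambda\le\varepsilon\rho$, that $\lambda/r$ stays small, and that $|\xi(t)-\xi(t_0)|\lesssim\sqrt\delta\,\rho(t)$. So the bubble exists on $[-\frac34,t_0]$, and Proposition 2.3 applies there.

Since $n\le4s$, we have $\int_{B_R}W\zeta\to+\infty$ as $R\to\infty$. Hence, for a fixed large $A_1\ge A$ and small $\varepsilon$,
$$\Theta\ge\lambda^{2s-m}+\int_{|x-\xi|\ge A_1\lambda}u\psi,\qquad\text{and so}\qquad\Theta\approx I.\tag{3.5}$$

*Step 2.* Let $\alpha=1-\frac34\gamma$ and $\alpha'=1-\frac23\gamma$. We claim that, for a fixed small $\theta$, the maximum of $\Theta\sigma^{-\alpha'}$ over $[-\frac34,t_0]$ is attained where $\sigma\le\sigma_0/\theta$.

Suppose it is attained at $t_1$ with $\sigma(t_1)>\sigma_0/\theta$. Scale so that $\sigma(t_1)=1$, write $\Theta_1=\Theta(t_1)$, and define $t_2$ by $\sigma(t_2)=\theta$. Then
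$$\Theta(t_2)\le\theta^{\alpha'}\Theta_1,\qquad I\lesssim\Theta_1\ \text{ on }[t_1,t_2].$$
Below, $o(1)$ denotes a quantity which, for fixed $\theta$, can be made small by choosing $\kappa$, then $\varepsilon$, then $\delta$.

By (2.7), $P_{t-\tau}\psi^*(\cdot,t)\ge c_\theta(\lambda(\tau)^{2s}+t-\tau)^{-\gamma}$ on $B_{\lambda(\tau)}(\xi(\tau))$. Duhamel's formula thus gives $J\le C_\theta\Theta_1$, and in particular $\int_{t_1}^{t_2}\mu\le C_\theta\Theta_1$.

Let $z(t)=\theta+t_2-t\le2$ and $\vartheta=z^{-\alpha}$. Multiply (2.8) by $\vartheta$, integrate, and use (2.9):
$$\theta^{-\alpha}\Theta(t_2)\ge\big(\tfrac12-o(1)\big)\Theta_1+\int_{t_1}^{t_2}\Big(\vartheta'\Theta+\tfrac12\vartheta P_\sigma u(\xi)-\vartheta\mu g(\sigma)\Big)dt.\tag{3.6}$$

At each time $\tau$, the function $u^p$ has mass at least $(1-o(1))\mu(\tau)$ within distance $o(1)$ of $\xi(t_1)$. Fix $\eta>0$. By (2.2), (3.5) and Lemma 6.1(c),
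$$P_\sigma u(\xi,t)\ge\int_{t_1}^t\mu(\tau)P_{\sigma+t-\tau}(0)\,d\tau-o(1)\Theta_1,\tag{3.7}$$
$$\Theta(t)\ge\int_{t_1<\tau<t-\eta}\mu(\tau)\big[g(t-\tau)-g(\sigma+t-\tau)\big]d\tau-o(1)\Theta_1,$$
where $\sigma=\sigma(t)$. Insert both bounds in (3.6), noting that
$$\frac d{dt}\,g(\sigma+t-\tau)=-\tfrac12P_{\sigma+t-\tau}(0).$$
The total coefficient of $\mu(\tau)$ is then at least
$$\int_{\tau+\eta<t<t_2}\vartheta'(t)\,g(t-\tau)\,dt-\theta^{-\alpha}g(z(\tau)).$$

Substitute $y=z(t)/z(\tau)$ and put $y_0=\theta/z(\tau)$. Since $\gamma\ge1-\alpha$, this coefficient is at least
$$g_0z(\tau)^{-\alpha-\gamma}\Big(\int_{y_0}^1\alpha y^{-\alpha-1}(1-y)^{\alpha-1}dy-y_0^{-\alpha}\Big)-C_\theta\eta^\alpha .$$
The integral equals $y_0^{-\alpha}(1-y_0)^\alpha\ge y_0^{-\alpha}(1-y_0)$. So the coefficient is at least
$$-g_0\theta^{1-\alpha}z(\tau)^{-1-\gamma}-C_\theta\eta^\alpha .$$

By (3.7) at $t=t_2$,
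$$\theta\int_{t_1}^{t_2}\mu z^{-1-\gamma}\lesssim\theta P_\theta u(\xi,t_2)+o(1)\Theta_1\lesssim\Theta(t_2)+o(1)\Theta_1 .$$
Choose $\eta$ small in terms of $\theta$, and then $\kappa,\varepsilon,\delta$. From (3.6) we conclude
$$\Theta_1\lesssim\theta^{-\alpha}\Theta(t_2)\le\theta^{\alpha'-\alpha}\Theta_1,$$
with a constant independent of $\theta$. This is false for small $\theta$, which proves the claim.

*Step 3.* By (2.3), $\Theta\lesssim I\lesssim\sigma^{1-\gamma/2}$. At $t=-\frac34$ we have $\sigma\approx1$ and $\Theta\gtrsim P_\sigma u(\xi)\gtrsim a$. Step 2 therefore gives
$$a\lesssim\sigma_0^{1-\gamma/2-\alpha'}=\sigma_0^{\gamma/6}\lesssim\ell_0^{m/3}.$$
Theorem 1.1 is proved. ∎

## 4. Type I blow-up

In this section $2s<n<6s$, and $u\not\equiv0$ is a solution existing up to time $0$. We measure concentration near the origin by
$$\ell(t)=\min_y\big(u(y,t)^{-1/m}+|y|\big).$$

Theorem 1.1 has the following consequence, for some $\delta_1=\delta_1(n,s)>0$. If $-2\le t'<t<0$ and $b>0$, then
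$$t-t'\ge b,\quad P_1u(0,t')\ge b,\quad\int_{t'}^tq^2\le\delta_1\qquad\Longrightarrow\qquad\ell(t)\ge c(b)\,r(t).\tag{4.1}$$
For $t\ge t'/2$ this follows by scaling. For $t<t'/2$, apply the theorem with the origin of space-time moved to $(x,2t-t')$, for each $|x|\le r(t)$, and use (2.4).

**Lemma 4.1.** *Let $K\ge2$ and $t_1<t_2\le t_3<0$, with $t_2-t_1\ge K^{-2s}|t_2|$. Suppose that $\ell\ge r/K$ on $[t_1,t_2]$ and $\int_{t_2}^{t_3}q^2\le B$. Then $\ell\ge r/K'$ on $[t_1,t_3]$, where $K'=K'(n,s,K,B)$.*

**Proof.** By subdividing $[t_2,t_3]$ we may assume $B=\delta_1$. Let $\bar t$ be the first time in $[t_2,t_3]$ at which $\ell=r/(2K)$. If there is none, we are done. Scale so that $\bar t=-1$. Then $\ell\ge\sqrt2\,\ell(\bar t)$ on $[t_1,\max(t_2,-2)]$.

Let $t$ be the first time after $t_1$ at which $\ell$ takes a given value in $[\ell(\bar t),\frac65\ell(\bar t)]$. Let $y$ be a minimizer at that time, and write $u(y,t)=\lambda^{-m}$. Let $t'$ be the first time at which $\ell=\ell(t)+\lambda/10$. Then $\max(t_2,-2)\le t'<t$.

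We have $u\le(\lambda/2)^{-m}$ in $B_{\lambda/2}(y)\times[t_1,t]$, and $t-t_1\ge\lambda^{2s}$. By (2.3) and the Hölder estimate, for a small $c>0$,
$$u\ge(1.01\lambda)^{-m}\quad\text{in }B_{c\lambda}(y)\times[t-c\lambda^{2s},t].\tag{4.2}$$
On the other hand, $u(\cdot,t')\le(1.05\lambda)^{-m}$ in $B_{c\lambda}(y)$. Hence $t'<t-c\lambda^{2s}$ and $\int_{t'}^tq\gtrsim\lambda^s$.

Start at $\bar t$ and repeat the step $t\mapsto t'$ until $\ell$ exceeds $\frac65\ell(\bar t)$. This takes finitely many steps, since $u$ is bounded. The scales obtained satisfy
$$\sum\lambda_i\ge1/K,\qquad\sum\lambda_i^s\lesssim1 .$$
Since $s<1$, one of them is at least $c(K)>0$. At that step, (4.2) provides a time in $[\max(t_2,-2),\bar t-c(K)]$ at which $P_1u(0,\cdot)\ge c(K)$. Now (4.1) applies to every time in $[\bar t,t_3]$. ∎

From now on $u$ is a solution on $[-1,0)$, and $\tau=-\log|t|$. We call the time interval $k\le\tau\le k+1$ the $k$-th *period*. Fix $0\le\chi\in C_c^\infty(0,1)$ with $\int\chi=1$, and let
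$$\tilde w(y)=-\frac1{2s}\,y\cdot\nabla w\approx\frac{|y|^2}{1+|y|^2}\,w(y).$$
Define
$$a_k=|t|^{\gamma/2}P_{|t|}u(0,t)\Big|_{\tau=k},\qquad D_k=\int_{k\le\tau\le k+1}q^2\,dt,$$
$$\mathcal E_k=\frac sn\iint\chi(\tau-k)\,u^{p+1}w(x/r)\,dx\,d\tau,\qquad Z_k=\int_k^{k+1}\!\!\int u^{p+1}\tilde w(x/r)\,dx\,d\tau .$$
These quantities are scale invariant, and $a_k\lesssim1$ by (2.3). The next lemma is our substitute for the formula of Giga and Kohn [12].

**Lemma 4.2** (Almost monotonicity). *There are $c,C_1>0$ such that, for $0\le j<k$,*
$$\mathcal E_k+\sum_{i=j+1}^{k-1}\big(\tfrac12D_i+cZ_i\big)\le\mathcal E_j+C_1\sum_{i=j+1}^{k+1}a_i^{2/p}.$$

**Proof.** Let
$$\Gamma(f_1,f_2)(x)=\frac{C_{n,s}}2\int\frac{(f_1(x)-f_1(y))(f_2(x)-f_2(y))}{|x-y|^{n+2s}}\,dy,\qquad e=\frac12\Gamma(u,u)-\frac{u^{p+1}}{p+1}.$$
We first show that for every $\kappa>0$,
$$\int\frac{\Gamma(u,w)^2}w\le\kappa\int\tilde w\,\Gamma(u,u)+C_\kappa\int u^2w.\tag{4.3}$$

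For $|x-y|\le\eta\le1$ we have $|w(x)-w(y)|\le|\nabla w(x)||x-y|+Cw(x)|x-y|^2$. Hence
$$|\Gamma(u,w)(x)|\lesssim\eta^{1-s}|\nabla w(x)|\,\Gamma(u,u)^{1/2}(x)+\int\big(u(x)+u(y)\big)k(x,y)\,dy,$$
where
$$k(x,y)=\big(w(x)+w(y)\big)\min\{1,|x-y|^2/\eta^2\}\,|x-y|^{-n-2s}.$$
This kernel is symmetric, and $\int k(x,y)\,dy\le C_\eta w(x)$. Also $|\nabla w|^2/w\lesssim\tilde w$. The Cauchy–Schwarz inequality gives (4.3).

Let $\Phi=\vartheta(\tau)w(x/r)$, where $\vartheta$ has compact support and $\vartheta'=\chi(\cdot-j)-\chi(\cdot-k)$. Then $0\le\vartheta\le1$, $\vartheta=1$ on $[j+1,k]$, and
$$\Phi_t=|t|^{-1}\big(\vartheta'w(x/r)-\vartheta\tilde w(x/r)\big).$$
Testing (1.1) with $\Phi u_t$ gives
$$\iint\Phi u_t^2=\iint\Phi_te-\iint u_t\Gamma(u,\Phi),$$
and therefore
$$\frac12\iint\Phi u_t^2\le\iint\Phi_te+\frac12\iint\frac{\Gamma(u,\Phi)^2}\Phi.\tag{4.4}$$

Next take $\Psi=\Phi_t$ or $\Psi=|t|^{-1}\vartheta\tilde w(x/r)$. Testing (1.1) with $\Psi u$ gives
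$$\iint\Psi\,\Gamma(u,u)=\iint\Psi u^{p+1}+\frac12\iint u^2\big(\Psi_t-(-\Delta)^s\Psi\big).$$
Since $|(-\Delta)^sw|+|(-\Delta)^s\tilde w|\lesssim w$, the last integral is $O(S)$, where
$$S=\int_j^{k+1}|t|^{-1}\int u^2w(x/r)\,dx\,d\tau .$$

Insert these identities and the rescaled form of (4.3) in (4.4). Since $\frac12-\frac1{p+1}=\frac sn$,
$$\mathcal E_k+\frac12\iint\Phi u_t^2+\Big(\frac sn-\kappa\Big)\iint\vartheta u^{p+1}\tilde w(x/r)\,dx\,d\tau\le\mathcal E_j+C_\kappa S .$$

After scaling the $i$-th period to $[-1,-1/e]$, (2.2) gives $\iint u^pw\lesssim a_{i+1}$ over that period. As $p>2$, Hölder's inequality yields $S\lesssim\sum_{i=j+1}^{k+1}a_i^{2/p}$. ∎

**Proof of Theorem 1.2.** By translation and scaling, it suffices to bound $r(t)^mu(0,t)$ for a solution on $[-1,0)$. Call a period *deep* if $\ell<r/\Lambda$ at some time in it, and *shallow* otherwise. Here $\Lambda$ is a large constant.

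*Step 1.* We show that if $\Lambda$ is large and the periods $j+1,\dots,k-1$ are deep, then
$$\mathcal E_k+\frac14\sum_{i=j+1}^{k-1}D_i\le\mathcal E_j+C.\tag{4.5}$$
Let $j+1\le i\le k-2$, and let $\delta$ be as in Theorem 1.1. There are two possibilities.

(a) $D_i+D_{i+1}>\delta$. We claim that
$$C_1a_i^{2/p}\le\tfrac1{16}(D_i+D_{i+1}).$$
If not, then $a_i\gtrsim1$ and $D_i+D_{i+1}\lesssim1$. Divide the $i$-th period into a bounded number of equal intervals so that $\int q^2\le\delta_1$ on one of them. By (2.2) and (4.1), $\ell\gtrsim r$ on the second half of that interval. Lemma 4.1 then gives $\ell\gtrsim r$ throughout period $i+1$. For large $\Lambda$ this is impossible, since that period is deep.

(b) $D_i+D_{i+1}\le\delta$. Let $l\le k-1$ be the largest index with $D_i+\dots+D_l\le\delta$. Period $l$ contains a point with $|y|\le r$ and $u\ge(\Lambda/r)^m$. Apply Theorem 1.1, scaled to start at $\tau=i$. For large $\Lambda$ it gives
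$$\Lambda^me^{\gamma(l-i)/2}\lesssim a_i^{-\beta}.$$
Either $l=k-1$, or $D_i+\dots+D_{l+1}>\delta$. In both cases, for some $c>0$,
$$a_i^{2/p}\lesssim\Lambda^{-c}\Big(e^{-c(k-i)}+\sum_{i'=i}^{k-1}e^{-c(i'-i)}D_{i'}\Big).$$

Sum over $i$, and use $a_i\lesssim1$ for the last three indices. For large $\Lambda$,
$$C_1\sum_{i=j+1}^{k+1}a_i^{2/p}\le\frac14\sum_{i=j+1}^{k-1}D_i+C .$$
Now (4.5) follows from Lemma 4.2.

*Step 2.* We show that $\mathcal E_k$ is bounded. Increase $\Lambda$ so that the periods $0$ and $1$ are shallow. From here on, constants may also depend on the supremum of $u$ over these two periods.

In a shallow period $i\ge1$, the function $r^mu$ is bounded for $|x|\le r/(2\Lambda)$. Hence $\mathcal E_i\le C(1+Z_i)$. Lemma 4.2 gives
$$\mathcal E_{i+1}\le\mathcal E_i+C,\qquad\mathcal E_{i+1}+cZ_i\le\mathcal E_{i-1}+C .$$
Together these yield $(1+c')\mathcal E_{i+1}\le\mathcal E_{i-1}+C$ with $c'>0$.

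Given $k\ge2$, let $i<k$ be the last shallow period before $k$. By (4.5),
$$\mathcal E_k\le\mathcal E_{i+1}+C\le(1+c')^{-1}\max_{l<k}\mathcal E_l+C .$$
Thus $\sup_k\mathcal E_k\le C$. By Lemma 4.2, also $D_k\le C$ for $k\ge1$.

*Step 3.* Let $k$ be a deep period, and let $i$ be the last shallow period before it. By (4.5) and Step 2, $D_{i+1}+\dots+D_k\le C$. Lemma 4.1 gives $\ell\ge r/K'$ in period $k$, with $K'$ independent of $k$. Therefore
$$u(0,t)\le\ell(t)^{-m}\le C|t|^{-\frac1{p-1}},\qquad-1<t<0 .$$

*Step 4.* Return to the interval $[0,T)$, with $T=1$. We have shown that a bound for $u$ on $[0,t']$ implies a type I bound on $[0,T')$, where $T'=\min\{1,t'/(1-e^{-2})\}$. If $T'<1$, this bounds $u$ on $[0,\frac12(t'+T')]$.

By comparison, $u\le2\|u_0\|_\infty$ up to time $c\|u_0\|_\infty^{1-p}$. Starting there, we reach $T'=1$ after a number of repetitions controlled by $\|u_0\|_\infty$. This gives the stated dependence of $C$.

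Finally, the existence time $T(u_0)$ is lower semicontinuous, by continuous dependence on the data. Suppose $u_0^j\to u_0$ in $L^\infty$ and $T(u_0^j)\ge T'>T(u_0)$. The estimate bounds the corresponding solutions uniformly on $[0,T(u_0)]$. Then $u$ is bounded on $[0,T(u_0))$, which is absurd. Theorem 1.2 is proved. ∎

## 5. Energy collapse in all dimensions

**Proof of Theorem 1.3.** We may assume $u_0\not\equiv0$. Let $t_j$ be the first time, if there is one, at which $\|u\|_\infty=4^j\|u_0\|_\infty$. Put
$$d_j=\int_{t_{j-1}}^{t_j}\|u_t\|_2^2\,dt=E(u(t_{j-1}))-E(u(t_j)).$$
Choose $x_j$ with $\ell_j^{-m}:=u(x_j,t_j)\ge\frac12\|u(t_j)\|_\infty$. Then
$$u\le2\ell_j^{-m}\ \text{ for }t\le t_j,\qquad\|u(t_{j-1})\|_\infty\le\tfrac12\ell_j^{-m}.\tag{5.1}$$

Comparison with the ordinary differential equation gives $t_j-t_{j-1}\gtrsim\ell_j^{2s}$. The Hölder estimate then gives $\|u(t_j)-u(t_{j-1})\|_2\gtrsim\ell_j^s$. Hence
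$$d_j\gtrsim\frac{\ell_j^{2s}}{t_j-t_{j-1}}.\tag{5.2}$$

Let $n>4s$. If $d_j+d_{j+1}$ were small, then by (5.2) both $t_j-t_{j-1}$ and $t_{j+1}-t_j$ would be large compared with $\ell_j^{2s}$. Lemma 3.1, with the origin of space-time at $(x_j,t_{j+1})$, would then contradict (5.1). So $d_j+d_{j+1}\gtrsim1$, and summing gives
$$E(u_0)-E(u(t))\ge c\log\frac{\|u(t)\|_\infty}{\|u_0\|_\infty}-C.\tag{5.3}$$
This is the estimate in (ii). If $T=\infty$, then $E(u(t))\ge0$ for all $t$ by Levine's concavity argument [15], so $u$ is bounded.

Now let $n\le4s$ and $T<\infty$. Theorem 1.2 gives $t_j-t_{j-1}\le T-t_{j-1}\le C\ell_j^{2s}$. So (5.2) again yields (5.3), this time with constants depending on $u$.

In all dimensions, (i) follows from (5.3) and the elementary lower bound $\|u(t)\|_\infty\gtrsim(T-t)^{-1/(p-1)}$. ∎

## 6. Appendix

Integrating (2.1) in $h$ gives
$$G_\sigma(x)\approx|x|^{-2m}(1+|x|/\rho)^{-4s},\qquad|\nabla^jG_\sigma|\lesssim|x|^{-j}G_\sigma,\qquad P_\sigma G\approx(\rho+|x|)^{-2m}.$$

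**Lemma 6.1.** *Let $(\lambda,\xi)=(1,0)$ and $\rho\ge1$.*

*(a) If $h\ge0$, $h+\sigma\le2\bar\rho^{\,2s}$ and $j\le2$, then*
$$|\nabla^jP_h\psi|\lesssim(1+h^{\frac1{2s}}+|x|)^{-2m-j}(1+|x|/\bar\rho)^{-4s}.$$
*In particular $|\psi|\lesssim\psi^*$. Also $|P_\sigma\zeta|\lesssim(\rho+|x|)^{-2m}$.*

*(b) For $1\le R\le\rho$ we have $P_{R^{2s}}G_\sigma\lesssim\psi^*$. If moreover $|x|\ge R$, then*
$$\int P_{R^{2s}}(y)\,|G_\sigma(x-y)-G_\sigma(x)|\,dy\lesssim\Big(\frac R{\min(|x|,\rho)}\Big)^sG_\sigma(x).$$

*(c) $P_\sigma\omega/P_\sigma\to1$ uniformly as $\rho\to\infty$, and $\psi/G_\sigma\to1$ as $\min(|x|,\rho)\to\infty$. In particular, there is $A=A(n,s)$ such that $\psi\gtrsim\psi^*$ whenever $|x|,\rho\ge A$.*

*(d) $|\partial_\mu\psi|\lesssim(1+|x|)^{-2m-2}\mathbf 1_{\{|x|\le\rho\}}+P_\sigma(x)$.*

**Proof.** (a) We have $|\nabla^j\omega|\lesssim(1+|x|)^{-n-2s-j}$. With $L=1+h^{1/(2s)}$ it follows that
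$$|\nabla^jP_h\omega|\lesssim L^{2s}(L+|x|)^{-n-2s-j}.$$
Indeed, for $|x|\le L$, put the derivatives on the wider factor of the convolution. For $|x|\ge L$, split it smoothly at $|y|\approx|x|/2$, and differentiate the factor evaluated away from its centre. Integrating this bound over $[h,h+\sigma]$ gives the first claim. The last claim follows from $|\zeta|\lesssim G$.

(b) The first claim follows by integrating (2.1). For the second, on the set $|x-y|\ge|x|/2$ we have
$$|G_\sigma(x-y)-G_\sigma(x)|\lesssim G_\sigma(x)\min\{1,|y|/|x|\}\le G_\sigma(x)(|y|/|x|)^s .$$
This part contributes at most $C(R/|x|)^sG_\sigma(x)$. On the remaining set, $P_{R^{2s}}(y)\lesssim R^{2s}|x|^{-n-2s}$. That part contributes at most a constant times
$$R^{2s}|x|^{-n-2s}\min(|x|,\rho)^{2s}\approx\Big(\frac R{\min(|x|,\rho)}\Big)^{2s}G_\sigma(x).$$

(c) Since $\int\omega=1$ and $|\omega|\lesssim P_1$, the statement about $\psi$ is (b) with $R=1$. The same splitting, with $P_\sigma$ in place of $G_\sigma$, gives $|P_\sigma\omega-P_\sigma|\lesssim\rho^{-s}P_\sigma$.

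(d) We have $|\partial_\mu\zeta|\lesssim(1+|x|)^{-2m-2}$, which is integrable. So $|P_\sigma\partial_\mu\zeta|\lesssim\rho^{-n}$, and (d) holds for $|x|\le\rho$.

For $|x|\ge\rho$, write $\partial_\mu\psi=G_\sigma*\partial_\mu\omega$. The function $\partial_\mu\omega$ is even, has integral zero, and is $O(w)$. Expanding $G_\sigma(x-y)$ to second order for $|y|\le|x|/2$, and estimating the rest directly, gives
$$|\partial_\mu\psi|\lesssim|x|^{-2s}G_\sigma(x)+\sigma|x|^{-n-2s}\lesssim P_\sigma(x).$$
Lemma 6.1 is proved. ∎
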